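\documentclass[11pt,twoside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Conj}[Th]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The Dirac determinant in high dimensions]{The Onofri inequality for the Dirac determinant and its failure in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Onofri inequality, which is dual to the sharp log-HLS inequality on $\s^2$, says that the round metric is extremal for the determinants of the Laplacian and of the squared Dirac operator among conformal metrics of equal area. The corresponding statements are known on $\s^4$ and $\s^6$, and Branson conjectured that they hold on every even-dimensional sphere. We disprove the Dirac part of this conjecture. In every sufficiently large even dimension, the log-determinant of the squared Dirac operator is unbounded from above and from below, at fixed volume, in every conformal class of every closed spin manifold. No finite number of moment constraints restores either bound. The proof expands the log-determinant over closed polygons in frequency space and isolates a family of octagons whose total contribution is a perfect square, with sign opposite to that of the quadratic term.
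\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $g_0$ be the round metric on the unit sphere $\s^n$, and let ${\rm d}\omega$ be its volume measure, normalized to have mass one. For $u\in H^1(\s^2)$ put
\begin{align*}
J_\alpha(u):=\alpha\int_{\s^2}|\nabla u|^2\dd\omega+2\int_{\s^2}u\dd\omega-\ln\int_{\s^2}e^{2u}\dd\omega .
\end{align*}
Moser \cite{Mos} proved that $J_1$ is bounded from below, and Onofri \cite{Ono} proved the sharp inequality $J_1\geq0$. Its dual form is the logarithmic Hardy--Littlewood--Sobolev (log-HLS) inequality of Carlen--Loss \cite{CL} and Beckner \cite{Bec}.

\medskip

Both inequalities improve under moment constraints. If $e^{2u}\dd\omega$ has its center of mass at the origin, then $J_\alpha(u)\geq0$ for all $\alpha\geq\frac12$. This theorem of Gui and Moradifam \cite{GM} sharpens results of Aubin \cite{Aub} and Chang--Yang \cite{CY87}. Chang and Hang \cite{CH} treated higher moments. Constrained log-HLS inequalities were recently obtained by Ghosh, Karmakar, Sinha and Verma \cite{GKSV}; the first-moment case was also proved independently by Andreasson, Berman and Svensson, as explained there. Beckner \cite{Bec} extended Onofri's inequality to $\s^n$, and the sharp center-of-mass improvement of his inequality has now been proved for all $n\geq3$ by Gui, Li, Wei and Ye \cite{GLWY}.

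\medskip

This circle of inequalities has a spectral origin. For a non-negative elliptic operator $A$ on a closed manifold, let $\zeta_A(s)=\sum\lambda^{-s}$, summed over the non-zero eigenvalues, and let $\det A:=\exp(-\zeta_A'(0))$. Denote by $Y_g$ the conformal Laplacian and by $D_g$ the Dirac operator of a metric $g$. If $g=e^{2u}g_0$ is a metric on $\s^2$ with the same area as $g_0$, Polyakov's formulas \cite{Pol} read
\begin{align}\label{dim2}
\ln\frac{\det Y_g}{\det Y_{g_0}}=-\frac13J_1(u),\qquad
\ln\frac{\det D_g^2}{\det D_{g_0}^2}=\frac13J_1(u).
\end{align}
So Onofri's inequality says exactly that the round metric is extremal for these two determinants; see also \cite{OPS}. The log-HLS inequality has a similar interpretation in terms of a regularized trace, due to Morpurgo \cite{Mor}.

\medskip

In higher even dimensions, Beckner's functional is only one part of the log-determinant. The remainder is a sum of curvature integrals whose number grows quickly with $n$. Branson, Chang and Yang \cite{BCY} controlled this remainder on $\s^4$, where the round metric minimizes $\det Y$ and maximizes $\det D^2$; see \cite{CY95} for general four-manifolds. Branson \cite{Bra} did the same on $\s^6$, where the roles of maximum and minimum are exchanged again. These results led to the following conjecture, which asks whether Onofri's theorem holds in every even dimension in its original spectral form (see \cite{Bra,Mol}).

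\begin{Conj}[Branson]\label{conj}
Let $n$ be even. Among the metrics on $\s^n$ that are conformal to $g_0$ and have the same volume, the round metric minimizes both
\begin{align*}
(-1)^{n/2}\ln\det Y_g\qquad\mbox{and}\qquad(-1)^{n/2+1}\ln\det D_g^2 .
\end{align*}
\end{Conj}

M{\o}ller \cite{Mol} showed that the second variation of the Dirac determinant at $g_0$ has the predicted sign in every dimension, up to at most finitely many directions. To our knowledge, neither part of the conjecture has been decided for any $n\geq8$.

\medskip

In this article we show that the Dirac part is false in all large dimensions. Our main result is the following.

\begin{Th}\label{main1}
There exists $n_0$ such that the following holds for every even $n\geq n_0$. Let $(M,g)$ be a closed spin manifold of dimension $n$, and let $\mathscr P$ be a finite-dimensional space of smooth real functions on $M$ that contains the constants. Let $\mathcal C$ be the set of all $u\in C^\infty(M)$ with
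\begin{align*}
\|u\|_\infty\leq e^{-n/31}\qquad\mbox{and}\qquad\int_Mfe^{nu}\dd v_g=\int_Mf\dd v_g\quad\mbox{for every } f\in\mathscr P .
\end{align*}
Then
\begin{align*}
\sup_{u\in\mathcal C}\ \ln\det D^2_{e^{2u}g}=+\infty\qquad\mbox{and}\qquad\inf_{u\in\mathcal C}\ \ln\det D^2_{e^{2u}g}=-\infty .
\end{align*}
\end{Th}

All the metrics in Theorem \ref{main1} have the same volume. On the sphere we may take for $\mathscr P$ the polynomials of degree at most $m$, which gives the constraints of \cite{CH,GKSV}.

\begin{Cor}\label{main2}
For every even $n\geq n_0$, the statement about $D^2$ in Conjecture \ref{conj} is false. More precisely, for every $m\geq0$, the functional $(-1)^{n/2+1}\ln\det D^2_{e^{2u}g_0}$ is unbounded from below on the set of all $u\in C^\infty(\s^n)$ for which $e^{nu}\dd\omega$ and ${\rm d}\omega$ have the same moments up to order $m$.
\end{Cor}

Thus in high dimensions the Dirac determinant satisfies no analogue of Onofri's sharp inequality, of Moser's inequality, or of Aubin's constrained inequality. The closest earlier result that we know is that of Gursky and Malchiodi \cite{GuM}. They proved that the log-determinant of the Paneitz operator and Cheeger's half-torsion are unbounded in both directions on four-manifolds. Their argument starts from explicit four-dimensional formulas, and it does not concern the two operators in Conjecture \ref{conj}.

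\medskip

We point out two limitations. We do not decide the part of Conjecture \ref{conj} that concerns $Y$, since our argument uses Clifford multiplication in an essential way. We also do not compute $n_0$. The value given by the proof is large, and the first dimension in which the conjecture fails remains unknown.

\subsection{Rapid oscillations and a mean functional}

Let $U_g(x)$ be the coefficient of $t^0$ in the small-time expansion of $\tr e^{-tD_g^2}(x,x)$. For a smooth function $m>0$ we write
\begin{align*}
\U_g[m]:=m^nU_{m^2g},
\end{align*}
and we drop the subscript when $g$ is the Euclidean metric of $\R^n$. We consider functions of the form
\begin{align}\label{wave}
w(x)=2\sum_{a=1}^r\varepsilon_a\cos(k_a\cdot x),\qquad\varepsilon_a>0,\quad\|w\|_\infty=2\sum_{a=1}^r\varepsilon_a\leq\frac12,
\end{align}
where $k_1,\dots,k_r\in\R^n$ are linearly independent. Such a function is periodic. Denoting by $\M$ the mean value of a periodic function on $\R^n$, we set
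\begin{align}\label{defA}
\A(w):=-2\int_0^1\M\Big[\frac{w}{1+tw}\,\U[1+tw]\Big]\dd t .
\end{align}
If a metric is multiplied by $(1+w(x/\epsilon))^2$ on a small ball, its log-determinant changes by about $\epsilon^{-n}\A(w)$ per unit volume. Conjecture \ref{conj} therefore requires $(-1)^{n/2}\A(w)\leq0$ for every $w$. This inequality does hold for a single cosine of small amplitude. We show that four suitably chosen cosines violate it.

\begin{Th}\label{main3}
There exist linearly independent vectors $k_1,\dots,k_4\in\R^4$ and numbers $\eta_1,\dots,\eta_4>\frac1{30}$ such that, for all sufficiently large even $n$, the function
\begin{align*}
w_n(x)=2\sum_{a=1}^4e^{-n\eta_a}\cos(k_a\cdot x),\qquad x\in\R^n=\R^4\times\R^{n-4},
\end{align*}
satisfies $(-1)^{n/2}\A(w_n)>0$.
\end{Th}

The proof needs no explicit formula for $U_g$. We expand $\A(w)$ as a sum over closed polygons whose sides are frequencies of $w$. A polygon contained in a ball of radius $R$ contributes at most about $R^n$ times the product of its amplitudes. We take four nearly parallel frequencies, of lengths $1,2,4,8$. The uniqueness of binary expansions then allows us to choose the amplitudes so that a single family of octagons dominates all other polygons. Each of these octagons is a pair of paths between the endpoints of its diameter, and the sum over the family factorizes as a square. The sign of this square comes from a computation in the Clifford algebra, and it is not the one predicted by the conjecture.

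\medskip

Two of our tools come from the theory of one-loop Feynman integrals. One is the use of Feynman parameters. The other is the factorization along a diameter, which is a Euclidean counterpart of Cutkosky's cutting rule \cite{Cut}. We prove everything that we need about them.

\medskip

The rest of the paper is arranged as follows. In Section \ref{sec:mean} we show that the sign of $\A$ controls the determinant on an arbitrary spin manifold. In Section \ref{sec:polygons} we derive the expansion over polygons and bound its terms. In Section \ref{sec:octagons} we compute the contribution of the octagons. In Section \ref{sec:proof} we choose the frequencies and amplitudes, and prove Theorems \ref{main3} and \ref{main1}. Throughout, $n=2j$ is even.

\section{The Polyakov formula and the mean functional}\label{sec:mean}

We use two classical facts. First, in local coordinates $U_g$ is a universal polynomial in the derivatives of the components of $g$, with coefficients that are smooth functions of these components, and each monomial contains exactly $n$ derivatives \cite{Gil}. Second, along a smooth path $g_t=e^{2u_t}g$ on a closed spin manifold one has the infinitesimal Polyakov formula \cite{BO,Bra}
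\begin{align}\label{polyakov}
\frac{{\rm d}}{{\rm d}t}\ln\det D^2_{g_t}=-2\int_M\dot u_t\,\big(U_{g_t}-\Pi_{g_t}\big)\dd v_{g_t}.
\end{align}
Here $\Pi_{g_t}=\sum_i|\psi_i|^2$ for an orthonormal basis $(\psi_i)$ of $\ker D_{g_t}$. The dimension of this kernel is a conformal invariant \cite{Hit}.

\begin{Prop}\label{localization}
Let $w$ be as in \eqref{wave}, and assume that $\A(w)\neq0$. Let $(M,g)$ and $\mathscr P$ be as in Theorem \ref{main1}. Then there are functions $u_\epsilon\in C^\infty(M)$, $0<\epsilon<1$, such that
\begin{align*}
\|u_\epsilon\|_\infty\leq2\|w\|_\infty,\qquad\int_Mfe^{nu_\epsilon}\dd v_g=\int_Mf\dd v_g\quad\mbox{for every } f\in\mathscr P,
\end{align*}
and such that $\epsilon^n\ln\det D^2_{e^{2u_\epsilon}g}$ converges, as $\epsilon\to0$, to a non-zero limit with the sign of $\A(w)$.
\end{Prop}

\begin{proof}
{\bf Step 1: The cut-off functions.} Fix $x_0\in M$ and coordinates centered at $x_0$ in which $g(x_0)$ is the identity matrix. For a constant metric $G$ on $\R^n$, let $\A_G$ be defined by \eqref{defA} with $\U_G$ in place of $\U$. The map $(G,c)\mapsto\A_G(cw)$ is continuous for $0\leq c\leq1$.

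Choose a smooth $\chi_0\geq0$ which vanishes near $x_0$ and for which $\int_M\chi_0ff'\dd v_g$ is an inner product on $\mathscr P$. For each $F\in L^1(M)$ there is a unique $f_F\in\mathscr P$ with
\begin{align}\label{correction}
\int_Mf\,(F+\chi_0f_F)\dd v_g=0\qquad\mbox{for every } f\in\mathscr P,
\end{align}
and $\|f_F\|_{C^l}\leq C_l\|F\|_{L^1}$ for every $l$. Take a coordinate ball $B$ around $x_0$, so small that
\begin{itemize}
\item[(a)] $\chi_0$ vanishes near $\overline B$;
\item[(b)] $\A_{g(x)}(w)$ has the sign of $\A(w)$ for all $x\in\overline B$;
\item[(c)] $|\chi_0f_F|\leq\|w\|_\infty$ whenever $F$ is supported in $B$ and $|F|\leq2^n$.
\end{itemize}
By (b) we can choose $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$, equal to $1$ on most of $B$, so that
\begin{align*}
c_\star:=\int_B\A_{g(x)}\big(\chi(x)w\big)\dd v_g(x)
\end{align*}
is non-zero and has the sign of $\A(w)$. In this integral $\chi(x)$ acts as a constant factor on $w$.

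\medskip

{\bf Step 2: The conformal factors.} Put
\begin{align*}
F_\epsilon(x)=\big(1+\chi(x)w(x/\epsilon)\big)^n-1,\qquad m_\epsilon=\big(1+F_\epsilon+\chi_0f_{F_\epsilon}\big)^{1/n},\qquad u_\epsilon=\ln m_\epsilon .
\end{align*}
The constraints hold by \eqref{correction}. On $B$ we have $m_\epsilon=1+\chi(x)w(x/\epsilon)$. Outside $B$, every derivative of $m_\epsilon$ is bounded independently of $\epsilon$. Moreover $|m_\epsilon-1|\leq\|w\|_\infty\leq\frac12$ everywhere, and so $|u_\epsilon|\leq2\|w\|_\infty$.

\medskip

{\bf Step 3: The limit.} We integrate \eqref{polyakov} along the path $e^{u_t}=1+t(m_\epsilon-1)$, $0\leq t\leq1$. Since $|\dot u_t|\leq1$, the term containing $\Pi_{g_t}$ is bounded independently of $\epsilon$. So is the contribution of $M\setminus B$.

In $B$, a derivative produces a factor $\epsilon^{-1}$ only when it falls on $w(x/\epsilon)$. By the structure of $U_g$ recalled above, we have, uniformly in $x\in B$ and $t\in[0,1]$,
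\begin{align*}
\epsilon^n\,\U_g\big[1+t(m_\epsilon-1)\big](x)=\U_{g(x)}\big[1+t\chi(x)w\big](x/\epsilon)+O(\epsilon).
\end{align*}
On the right, $g(x)$ and $\chi(x)$ are frozen constants. If $H(x,y)$ is continuous, and periodic in $y$, then $\int_BH(x,x/\epsilon)\dd v_g\to\int_B\M[H(x,\cdot)]\dd v_g$. Hence $\epsilon^n\ln\det D^2_{e^{2u_\epsilon}g}\to c_\star$.
\end{proof}

\section{Expansion of the mean functional over closed polygons}\label{sec:polygons}

\subsection{Notation}

Let $\gamma_1,\dots,\gamma_n$ be Hermitian matrices of size $2^j$ with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$, and let $\gamma(\xi)=\sum_a\xi_a\gamma_a$. The Euclidean Dirac operator is $D_0=-i\sum_a\gamma_a\partial_a$. We write $\langle X\rangle=2^{-j}\tr X$.

Since $n$ is even, the monomials $\gamma_{a_1}\cdots\gamma_{a_l}$ with $a_1<\dots<a_l$ form a basis of the matrix algebra, and all of them except the identity have trace zero. Consequently $\langle\gamma(\xi_1)\cdots\gamma(\xi_l)\rangle$ vanishes when $l$ is odd. When $l$ is even, it is a polynomial in the products $\xi_a\cdot\xi_b$. This polynomial does not depend on $n$, and it is unchanged if the order of the factors is reversed.

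\medskip

Let $w$ be as in \eqref{wave}. A \emph{polygon} with $p\geq1$ sides is a sequence $P=(h_1,\dots,h_p)$ of vectors from $\{\pm k_1,\dots,\pm k_r\}$ with $h_1+\dots+h_p=0$. Its vertices are
\begin{align*}
v_0=0,\qquad v_a=h_1+\dots+h_a\quad(1\leq a\leq p-1).
\end{align*}
By linear independence, $k_a$ and $-k_a$ occur in $P$ the same number of times, say $q_a$. We call $q=(q_1,\dots,q_r)$ the \emph{type} of $P$, and we write $|q|=\sum_aq_a$. Then $p=2|q|$ is even. The \emph{weight} of $P$ is $w_P=\prod_a\varepsilon_a^{2q_a}$.

Let $\Sigma_p$ be the simplex of all $s=(s_0,\dots,s_{p-1})$ with $s_a\geq0$ and $\sum_as_a=1$. We give it the measure ${\rm d}s={\rm d}s_1\cdots{\rm d}s_{p-1}$, of total mass $1/(p-1)!$. For $s\in\Sigma_p$ put
\begin{align*}
\bar v=\sum_as_av_a,\qquad y_a(s)=v_a-\bar v,\qquad V(s)=\sum_as_a|y_a(s)|^2 .
\end{align*}
Let $\s^n_+$ be the hemisphere of unit vectors $\theta=(\theta_0,\theta')\in\R\times\R^n$ with $\theta_0>0$. Its surface measure is denoted by ${\rm d}\theta$, and its area by $|\s^n_+|$. Let $T_l(\theta;y)$ be the part of
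\begin{align*}
\Big\langle\prod_{a=0}^{p-1}\big(\theta_0+i\gamma(\theta')+i\gamma(y_a)\big)\Big\rangle
\end{align*}
which is homogeneous of degree $l$ in $y=(y_0,\dots,y_{p-1})$. The factors are ordered by increasing $a$. Finally, define
\begin{align}\label{defI}
I_n(P):=\sum_{l=0}^{\min(j,p/2)}(-1)^l\,\frac{(p+j-l-1)!}{(j-l)!}\int_{\Sigma_p}\int_{\s^n_+}V(s)^{j-l}\,\theta_0^{p-1}\,T_{2l}\big(\theta;y(s)\big)\dd\theta\dd s .
\end{align}
A cyclic permutation of the sides translates the vertices and relabels them cyclically. It therefore does not change $I_n(P)$.

\subsection{The expansion}

\begin{Prop}\label{expansion}
For every $w$ as in \eqref{wave},
\begin{align*}
(-1)^j\A(w)=\frac{2^{j+1}}{(2\pi)^n}\sum_{p\geq2}\ \frac1p\sum_{P\ {\rm with}\ p\ {\rm sides}}w_P\,I_n(P).
\end{align*}
\end{Prop}

\begin{proof}
{\bf Step 1: The heat coefficient in terms of the resolvent.} By conformal covariance \cite{Hit}, the Dirac operator of the metric $m^2{\rm d}x^2$ is
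\begin{align*}
m^{-\frac{n+1}2}D_0\,m^{\frac{n-1}2}=m^{-\frac{n+1}2}A\,m^{\frac{n+1}2},\qquad A:=D_0\,m^{-1}.
\end{align*}
Conjugation by a function does not change the diagonal of a kernel. Hence $\U[m]$ is the coefficient of $t^0$ in $\tr e^{-tA^2}(x,x)$, the kernel being taken with respect to ${\rm d}x$.

Let $r_n(x,\xi,\lambda)$ be the term of order $-2-n$ in the parameter-dependent symbol of $(A^2-\lambda)^{-1}$. It is a finite sum of terms
\begin{align*}
c(x)\,\xi^\alpha\big(m^{-2}|\xi|^2-\lambda\big)^{-l},\qquad|\alpha|+n=2l-2 .
\end{align*}
One obtains $(2\pi)^n\U[m]$ by replacing $(m^{-2}|\xi|^2-\lambda)^{-l}$ with $e^{-|\xi|^2/m^2}/(l-1)!$, integrating in $\xi$ and taking the trace \cite[Chapter 1]{Gil}. On the other hand, the relation $|\alpha|+n=2l-2$ gives
\begin{align*}
\int_{\R^n}\frac{\xi^\alpha\dd\xi}{(m^{-2}|\xi|^2+1)^l}
&=\int_0^\infty\frac{\tau^{l-1}e^{-\tau}}{(l-1)!}\int_{\R^n}\xi^\alpha e^{-\tau|\xi|^2/m^2}\dd\xi\dd\tau\\
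&=\frac1{(l-1)!}\int_{\R^n}\xi^\alpha e^{-|\xi|^2/m^2}\dd\xi .
\end{align*}
Therefore $(2\pi)^n\U[m]=\int\tr r_n(x,\xi,-1)\dd\xi$.

For real $\mu\neq0$ we have the identities
\begin{align*}
\mu^2(A^2+\mu^2)^{-1}=\frac{i\mu}2\big[(A+i\mu)^{-1}-(A-i\mu)^{-1}\big],\qquad(A+i\mu)^{-1}=m\,(D_0+i\mu m)^{-1}.
\end{align*}
They hold for formal symbols, homogeneous term by homogeneous term in $(\xi,\mu)$. The terms of the symbol of $(D_0+i\mu m)^{-1}$ are
\begin{align*}
b_0^\mu=\big(\gamma(\xi)+i\mu m(x)\big)^{-1},\qquad b_{l+1}^\mu=-b_0^\mu\,D_0b_l^\mu,
\end{align*}
where $D_0$ acts in the variable $x$. We conclude that
\begin{align}\label{Uformula}
\U[m](x)=\frac{m(x)}{2(2\pi)^n}\sum_{\mu=\pm1}i\mu\int_{\R^n}\tr b_n^\mu(x,\xi)\dd\xi .
\end{align}

\medskip

{\bf Step 2: The Neumann series.} Let $m=1+tw$ and $\mu=\pm1$. The function $b_n^\mu$ is holomorphic in $t$ for $|t|<2$, and it is $O((1+|\xi|)^{-n-1})$ locally uniformly in $t$. Its Taylor series in $t$ may therefore be inserted in \eqref{Uformula} and \eqref{defA} and integrated term by term.

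To find this series, observe that $b_n^\mu$ is the coefficient of $z^n$ in the formal power series
\begin{align*}
\big(\gamma(\xi)+zD_0+i\mu+i\mu tw\big)^{-1}\,1 .
\end{align*}
Put $S(\xi)=(\gamma(\xi)+i\mu)^{-1}$. The operator $(\gamma(\xi)+zD_0+i\mu)^{-1}$ acts on $e^{iv\cdot x}$ as multiplication by $S(\xi+zv)$. Writing $w=\sum_hw_he^{ih\cdot x}$, we obtain
\begin{align*}
b_n^\mu=\sum_{p\geq1}(-i\mu t)^{p-1}\sum_{h_1,\dots,h_{p-1}}w_{h_1}\cdots w_{h_{p-1}}\,e^{iv_{p-1}\cdot x}\,[z^n]\,S(\xi+zv_{p-1})\cdots S(\xi+zv_0),
\end{align*}
where $[z^n]$ denotes the coefficient of $z^n$.

In \eqref{defA}, the factor $m$ from \eqref{Uformula} cancels the denominator $1+tw$. Multiplying by $w$ and taking the mean closes the polygon, and the integral in $t$ gives a factor $1/p$. Next,
\begin{align*}
-i\mu S(\xi)=-\frac{1+i\mu\gamma(\xi)}{1+|\xi|^2}.
\end{align*}
The number $p$ is even. Products of an odd number of matrices $\gamma$ have trace zero, so both signs of $\mu$ give the same trace. After reversing the order of the factors, we arrive at
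\begin{align}\label{AK}
\A(w)=\frac{2^{j+1}}{(2\pi)^n}\sum_{p}\frac1p\sum_Pw_PK(P),\qquad
K(P):=\int_{\R^n}[z^n]\Big\langle\prod_{a=0}^{p-1}\frac{1+i\gamma(\xi+zv_a)}{1+|\xi+zv_a|^2}\Big\rangle\dd\xi .
\end{align}

\medskip

{\bf Step 3: Feynman parameters.} It remains to show that $K(P)=(-1)^jI_n(P)$. We use
\begin{align*}
\prod_{a=0}^{p-1}\frac1{B_a}=(p-1)!\int_{\Sigma_p}\frac{{\rm d}s}{(\sum_as_aB_a)^p},\qquad\sum_as_a|\xi+zv_a|^2=|\xi+z\bar v|^2+z^2V .
\end{align*}
These give $K(P)=(p-1)!\int_{\Sigma_p}\int_{\R^n}[z^n]\,\Phi(\xi+z\bar v,z)\dd\xi\dd s$, where
\begin{align*}
\Phi(\xi,z)=\frac{\big\langle\prod_a\big(1+i\gamma(\xi)+iz\gamma(y_a)\big)\big\rangle}{(1+|\xi|^2+z^2V)^p}=:\sum_{l\geq0}z^l\Phi_l(\xi).
\end{align*}
The rational function $\Phi_l$ is $O(|\xi|^{-p-l})$, and each derivative gains one power of decay. Now
\begin{align*}
[z^n]\,\Phi(\xi+z\bar v,z)=\sum_{l=0}^n\frac{(\bar v\cdot\nabla)^{n-l}\Phi_l(\xi)}{(n-l)!}.
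\end{align*}
Each term with $l<n$ is the divergence of a field which is $O(|\xi|^{-n-1})$, so its integral vanishes. Only $\Phi_n$ remains. The binomial series gives
\begin{align*}
(p-1)!\,\Phi_n(\xi)=\sum_l(-1)^{j-l}\,\frac{(p+j-l-1)!}{(j-l)!}\,\frac{V^{j-l}\,T_{2l}\big((1,\xi);y\big)}{(1+|\xi|^2)^{p+j-l}},
\end{align*}
where $T_{2l}$ is extended as a homogeneous polynomial of degree $p-2l$ in its first argument. Finally, substitute $(1,\xi)=\theta/\theta_0$ with $\theta\in\s^n_+$. Then $1+|\xi|^2=\theta_0^{-2}$ and ${\rm d}\xi=\theta_0^{-n-1}{\rm d}\theta$. The resulting power of $\theta_0$ is
\begin{align*}
-(p-2l)+2(p+j-l)-(n+1)=p-1,
\end{align*}
and we obtain $K(P)=(-1)^jI_n(P)$.
\end{proof}

\subsection{A uniform bound and the quadratic term}

\begin{Lem}\label{bound}
If the vertices of a polygon $P$ with $p$ sides lie in a closed ball of radius $R$, then
\begin{align*}
|I_n(P)|\leq(3n)^p\,|\s^n_+|\,R^n .
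\end{align*}
For a polygon of type $q$ one may take $R=\frac12\sum_aq_a|k_a|$.
\end{Lem}

\begin{proof}
We have $V\leq R^2$ and $|y_a|\leq2R$. The matrix $\theta_0+i\gamma(\theta')$ is unitary and $\|\gamma(y_a)\|=|y_a|$, so $|T_{2l}|\leq\binom p{2l}(2R)^{2l}$. Also
\begin{align*}
\frac{(p+j-l-1)!}{(j-l)!\,(p-1)!}\leq\binom{p+j-1}{p-1}\leq(j+1)^{p-1}\leq n^p,\qquad\sum_l\binom p{2l}2^{2l}\leq3^p .
\end{align*}
This proves the bound.

For the last statement, take two points that divide a closed curve of length $L$ into arcs of equal length. The distances from any point of the curve to these two points add up to at most $L/2$. So the curve lies within $L/4$ of their midpoint. In our case $L=2\sum_aq_a|k_a|$.
\end{proof}

\begin{Lem}\label{quadratic}
For every even $n$ and all sufficiently small $\varepsilon>0$, we have $(-1)^j\A(2\varepsilon\cos x_1)<0$.
\end{Lem}

\begin{proof}
For $P=(h,-h)$ one finds $V=s_0s_1|h|^2$, $T_0=2\theta_0^2-1$ and $T_2=-y_0\cdot y_1=V$. Since $\int_{\s^n_+}\theta_0^3\dd\theta=\frac1{j+1}\int_{\s^n_+}\theta_0\dd\theta$, formula \eqref{defI} gives
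\begin{align}\label{twogon}
I_n(P)&=\int_{\Sigma_2}V^j\dd s\int_{\s^n_+}\theta_0\big[(j+1)(2\theta_0^2-1)-j\big]\dd\theta\notag\\
&=-(n-1)\,\frac{(j!)^2}{(n+1)!}\,|h|^n\int_{\s^n_+}\theta_0\dd\theta<0 .
\end{align}
By Lemma \ref{bound}, the polygons with at least four sides contribute $O(\varepsilon^4)$.
\end{proof}

For $n=2$, Proposition \ref{expansion} and \eqref{twogon} show that the quadratic part of $\A(w)$ is $\frac1{12\pi}\M[|\nabla w|^2]$. This agrees with \eqref{dim2}. For general $n$, the sign in Lemma \ref{quadratic} is the one predicted by Conjecture \ref{conj}.

\section{The contribution of the octagons}\label{sec:octagons}

In this section $k_1,\dots,k_4\in\R^4\subset\R^n$ are fixed linearly independent vectors such that $k_a\cdot k_b>0$ for all $a,b$. Put
\begin{align*}
Q=k_1+k_2+k_3+k_4,\qquad\varrho=\tfrac12|Q| .
\end{align*}
For a non-empty proper subset $E$ of $\{1,2,3,4\}$, put
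\begin{align*}
k_E=\sum_{a\in E}k_a,\qquad d_E=k_E\cdot(Q-k_E)=\sum_{a\in E,\ b\notin E}k_a\cdot k_b>0 .
\end{align*}
For a permutation $\pi$ of $\{1,2,3,4\}$, let $E_l(\pi)=\{\pi(1),\dots,\pi(l)\}$ and $d_\pi=d_{E_1(\pi)}d_{E_2(\pi)}d_{E_3(\pi)}$. To two permutations $\pi,\sigma$ we attach the octagon
\begin{align*}
P_{\pi,\sigma}=\big(k_{\pi(1)},k_{\pi(2)},k_{\pi(3)},k_{\pi(4)},-k_{\sigma(4)},-k_{\sigma(3)},-k_{\sigma(2)},-k_{\sigma(1)}\big).
\end{align*}
Its vertices are $v_0=0$, $v_4=Q$, and $v_l=k_{E_l(\pi)}$, $v_{8-l}=k_{E_l(\sigma)}$ for $l=1,2,3$. Finally, set
\begin{align*}
\Theta:=\sum_\pi\frac{\sgn\pi}{d_\pi}.
\end{align*}

The next result should be compared with \eqref{twogon}: the sign is reversed.

\begin{Prop}\label{octagons}
If $\Theta\neq0$, there is $c>0$ such that, for all sufficiently large even $n$,
\begin{align*}
\sum_{\pi,\sigma}I_n(P_{\pi,\sigma})\geq c\,n^{-3}\,|\s^n_+|\,\varrho^n .
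\end{align*}
\end{Prop}

\begin{proof}
{\bf Step 1: The integral over the hemisphere.} Let $\beta_n=\int_{\s^n_+}\theta_0^7\dd\theta$. The mean of $\theta_0^2$ over $\s^n_+$ is $1/(n+1)$, so Jensen's inequality gives
\begin{align}\label{betan}
\beta_n\geq(n+1)^{-7/2}\,|\s^n_+| .
\end{align}
Under the probability measure $\beta_n^{-1}\theta_0^7\dd\theta$, the mean of $\theta_0^2$ is $8/(n+8)$, and the mean of the square of any other coordinate is $1/(n+8)$.

For $y_a\in\R^4$, the function $T_{2l}(\theta;y)$ is a polynomial in $y$, $\theta_0$, $|\theta'|^2=1-\theta_0^2$ and the first four coordinates of $\theta'$. This polynomial does not depend on $n$. Let $e$ be the fifth coordinate vector of $\R^n$. It follows that, uniformly for bounded $y$,
\begin{align}\label{thetalimit}
\beta_n^{-1}\int_{\s^n_+}\theta_0^7\,T_{2l}(\theta;y)\dd\theta\longrightarrow T_{2l}\big((0,e);y\big)\qquad\mbox{as }n\to\infty .
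\end{align}

\medskip

{\bf Step 2: The integral over the simplex.} Fix $P=P_{\pi,\sigma}$, and put $d_a=v_a\cdot(Q-v_a)$. Then $d_0=d_4=0$, and the other six numbers $d_a$ are positive, with product $d_\pi d_\sigma$. Since $|v_a-Q/2|^2=\varrho^2-d_a$, we have
\begin{align*}
\varrho^2-V(s)=\sum_{a\neq0,4}s_ad_a+\Big|(s_4-s_0)\frac Q2+\sum_{a\neq0,4}s_a\Big(v_a-\frac Q2\Big)\Big|^2 .
\end{align*}
The right-hand side is at least $c_0\big(\sum_{a\neq0,4}s_a+(s_4-s_0)^2\big)$ for some $c_0>0$. So $V$ attains its maximum $\varrho^2$ only at $s_0=s_4=\frac12$. At that point $y_a$ equals $y_a^\star:=v_a-Q/2$.

Substitute $s_a=\nu_a/j$ for $a\neq0,4$, and $s_4-s_0=\nu/\sqrt j$. Then ${\rm d}s=\frac12j^{-13/2}\dd\nu\prod_a{\rm d}\nu_a$. For fixed $l$,
\begin{align*}
\big(V/\varrho^2\big)^{j-l}\longrightarrow\exp\Big(-\nu^2-\varrho^{-2}\sum_{a\neq0,4}\nu_ad_a\Big),
\end{align*}
and the lower bound above provides an integrable majorant. We also have $(j+7-l)!/(j-l)!=j^7(1+o(1))$. Together with \eqref{thetalimit}, dominated convergence in \eqref{defI} yields
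\begin{align}\label{laplace}
I_n(P_{\pi,\sigma})=\frac{\sqrt\pi}2\,j^{1/2}\beta_n\,\varrho^{n+12}\Big(\frac{\tau_{\pi,\sigma}}{d_\pi d_\sigma}+o(1)\Big),
\end{align}
where
\begin{align*}
\tau_{\pi,\sigma}=\sum_{l=0}^4(-1)^l\varrho^{-2l}\,T_{2l}\big((0,e);y^\star\big).
\end{align*}

Let $\Gamma=\gamma(e)$. Since $i^8=1$, the number $T_l((0,e);y)$ is the part of degree $l$ of $\langle\prod_a(\Gamma+\gamma(y_a))\rangle$. It vanishes for odd $l$, because $\Gamma$ then occurs an odd number of times and $e$ is orthogonal to every $y_a$. Hence
\begin{align}\label{tau}
\tau_{\pi,\sigma}=\langle X_0X_1\cdots X_7\rangle,\qquad X_a:=\Gamma+i\gamma(y_a^\star)/\varrho .
\end{align}

\medskip

{\bf Step 3: Factorization of the trace.} Put $G=\gamma(Q/|Q|)$ and $\Lambda_\pm=\Gamma\pm iG$. Then $X_0=\Lambda_-$ and $X_4=\Lambda_+$, and
\begin{align}\label{null}
\Lambda_\pm^2=0,\qquad\Lambda_+\Lambda_-=2-2i\Gamma G,\qquad\Lambda_+\Lambda_-\Lambda_+=4\Lambda_+,\qquad\Lambda_-\Lambda_+\Lambda_-=4\Lambda_- .
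\end{align}
Let $W$ be the three-dimensional orthogonal complement of $Q$ in $\R^4$. Let ${\rm Cl}(W)$ be the real algebra generated by the matrices $\gamma(z)$, $z\in W$. Odd elements of ${\rm Cl}(W)$ anticommute with $\Lambda_\pm$.

For $l=1,2,3$, decompose $y_l^\star/\varrho=t_lQ/|Q|+z_l$ with $z_l\in W$. Writing $Z_l=\gamma(z_l)$, we have
\begin{align*}
X_l=\alpha_l^+\Lambda_++\alpha_l^-\Lambda_-+iZ_l,\qquad\alpha_l^\pm=\tfrac12(1\pm t_l).
\end{align*}
Now expand $\Lambda_-X_1X_2X_3\Lambda_+$. By \eqref{null}, a term vanishes unless its factors $\Lambda_\pm$ alternate. So $X_1X_2X_3$ must contribute either no such factor, or exactly one $\Lambda_+$ followed by one $\Lambda_-$. This gives
\begin{align}\label{half}
\Lambda_-X_1X_2X_3\Lambda_+=-i\,\Lambda_-N_\pi\Lambda_+,
\end{align}
where
\begin{align*}
N_\pi:=Z_1Z_2Z_3-4\big(\alpha_2^+\alpha_3^-Z_1-\alpha_1^+\alpha_3^-Z_2+\alpha_1^+\alpha_2^-Z_3\big).
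\end{align*}
The matrix $N_\pi$ is an odd element of ${\rm Cl}(W)$, and it depends only on $\pi$.

Let $X\mapsto\widetilde X$ be the complex-linear anti-automorphism of the matrix algebra which fixes every $\gamma_a$. The vertices $v_7,v_6,v_5$ are related to $\sigma$ as $v_1,v_2,v_3$ are to $\pi$. Applying the anti-automorphism to \eqref{half} for $\sigma$, we get
\begin{align}\label{otherhalf}
\Lambda_+X_5X_6X_7\Lambda_-=-i\,\Lambda_+\widetilde N_\sigma\Lambda_- .
\end{align}
We insert \eqref{half} in \eqref{tau}, move the first factor to the end of the trace, and use \eqref{otherhalf}. This gives
\begin{align*}
\tau_{\pi,\sigma}&=-i\,\big\langle N_\pi\Lambda_+X_5X_6X_7\Lambda_-\big\rangle
=-\big\langle N_\pi\Lambda_+\widetilde N_\sigma\Lambda_-\big\rangle\\
&=\big\langle N_\pi\widetilde N_\sigma\Lambda_+\Lambda_-\big\rangle
=2\,\big\langle N_\pi\widetilde N_\sigma\big\rangle .
\end{align*}
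The third equality holds because $\widetilde N_\sigma$ is odd. The last one holds because $\langle X\Gamma G\rangle=0$ for every $X\in{\rm Cl}(W)$. Therefore
\begin{align}\label{square}
\sum_{\pi,\sigma}\frac{\tau_{\pi,\sigma}}{d_\pi d_\sigma}=2\,\langle N\widetilde N\rangle,\qquad N:=\sum_\pi\frac{N_\pi}{d_\pi}\in{\rm Cl}(W).
\end{align}

\medskip

{\bf Step 4: The square does not vanish.} Fix an orthonormal basis of $W$, and expand $N$ in the corresponding monomials. The coefficients are real, and $\langle N\widetilde N\rangle$ is the sum of their squares. The component of degree three of $N_\pi$ is $z_1\wedge z_2\wedge z_3$.

Let $k_a^\perp$ be the orthogonal projection of $k_a$ to $W$. Then $\varrho z_l=k^\perp_{\pi(1)}+\dots+k^\perp_{\pi(l)}$, and $k_1^\perp+\dots+k_4^\perp=0$. Hence
\begin{align*}
z_1\wedge z_2\wedge z_3=\varrho^{-3}\,k^\perp_{\pi(1)}\wedge k^\perp_{\pi(2)}\wedge k^\perp_{\pi(3)}=\varrho^{-3}\,(\sgn\pi)\;k_1^\perp\wedge k_2^\perp\wedge k_3^\perp .
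\end{align*}
The last wedge product is non-zero, since $k_1,k_2,k_3,Q$ are linearly independent. Thus
\begin{align*}
\langle N\widetilde N\rangle\geq\varrho^{-6}\,\Theta^2\,\big|k_1^\perp\wedge k_2^\perp\wedge k_3^\perp\big|^2>0,
\end{align*}
and this bound does not depend on $n$. The proposition follows from \eqref{betan}, \eqref{laplace} and \eqref{square}.
\end{proof}

The hypothesis $\Theta\neq0$ holds generically.

\begin{Lem}\label{generic}
As a rational function of the six variables $x_{ab}=k_a\cdot k_b$, $a<b$, the sum $\Theta$ is not identically zero.
\end{Lem}

\begin{proof}
The $d_E$ are linear forms in these variables, and $d_E=d_{E^c}$. The seven forms so obtained involve different sets of variables, so no two of them are proportional. The form
\begin{align*}
d_{\{1,2\}}=x_{13}+x_{14}+x_{23}+x_{24}
\end{align*}
occurs in $d_\pi$ exactly when $E_2(\pi)$ is $\{1,2\}$ or $\{3,4\}$. These eight permutations contribute
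\begin{align*}
\frac2{d_{\{1,2\}}}\Big(\frac1{d_{\{1\}}}-\frac1{d_{\{2\}}}\Big)\Big(\frac1{d_{\{4\}}}-\frac1{d_{\{3\}}}\Big)
\end{align*}
to $\Theta$. Neither of the forms
\begin{align*}
d_{\{1\}}-d_{\{2\}}=x_{13}+x_{14}-x_{23}-x_{24},\qquad d_{\{3\}}-d_{\{4\}}=x_{13}+x_{23}-x_{14}-x_{24}
\end{align*}
is a multiple of $d_{\{1,2\}}$. So $\Theta$ has a pole along the hyperplane $d_{\{1,2\}}=0$.
\end{proof}

\section{Failure of the Onofri inequality: Theorems \ref{main3} and \ref{main1}}\label{sec:proof}

\noindent
{\bf Proof of Theorem \ref{main3}:}

\begin{proof}
{\bf Step 1: The frequencies and the amplitudes.} Let $(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(1,2,4,8)$. Consider vectors $k_a=\kappa_af_a$, where $f_1,\dots,f_4\in\R^4$ are linearly independent unit vectors with
\begin{align}\label{close}
|f_a-f_b|<10^{-4}\qquad\mbox{for all }a,b .
\end{align}
The six products $f_a\cdot f_b$, $a<b$, of such quadruples fill a non-empty open subset of $\R^6$. By Lemma \ref{generic} we can fix a quadruple with $\Theta\neq0$. Put
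\begin{align*}
\delta=\frac1{2000},\qquad\eta_a=\frac12\Big(\frac{\kappa_a}{15}+\delta\Big)>\frac1{30},\qquad\varepsilon_a=e^{-n\eta_a},\qquad\lambda=\ln\frac{15}2-1 .
\end{align*}
For large $n$, the function $w=w_n$ satisfies \eqref{wave}. A polygon of type $q$ has weight
\begin{align*}
w_P=\exp\Big(-n\Big(\frac\ell{15}+\delta|q|\Big)\Big),\qquad\ell:=q_1+2q_2+4q_3+8q_4 .
\end{align*}
We call a polygon \emph{principal} if it is a cyclic permutation of some $P_{\pi,\sigma}$.

\medskip

{\bf Step 2: The principal polygons.} They have type $(1,1,1,1)$. Each $P_{\pi,\sigma}$ has eight distinct cyclic permutations, and different pairs $(\pi,\sigma)$ give different ones. This multiplicity cancels the factor $1/p=1/8$ in Proposition \ref{expansion}.

By \eqref{close}, $|Q|\geq15(1-10^{-4})$, and so $\ln\varrho\geq\ln\frac{15}2-\frac\delta2$. Proposition \ref{octagons} now gives, for large $n$,
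\begin{align}\label{mainterm}
\sum_{P\ {\rm principal}}\frac{w_PI_n(P)}8=e^{-n(1+4\delta)}\sum_{\pi,\sigma}I_n(P_{\pi,\sigma})\geq c\,n^{-3}\,|\s^n_+|\,e^{n(\lambda-\frac92\delta)} .
\end{align}

\medskip

{\bf Step 3: The other polygons.} We claim that every polygon $P$ of type $q$ which is not principal lies in a ball of some radius $R$ satisfying
\begin{align}\label{score}
w_PR^n\leq\exp\Big(n\big(\lambda-\delta\max\{5,|q|\}\big)\Big).
\end{align}

Suppose first that $q\neq(1,1,1,1)$. By Lemma \ref{bound} we may take $R=\ell/2$. Then
\begin{align*}
\frac1n\ln(w_PR^n)=\varphi(\ell)-\delta|q|,\qquad\varphi(\ell):=\ln\frac\ell2-\frac\ell{15}.
\end{align*}
The function $\varphi$ is concave and attains its maximum $\lambda$ at $15$. Furthermore
\begin{align*}
\varphi(16)-\lambda=\ln\frac{16}{15}-\frac1{15}<-0.0021,\qquad\varphi(14)-\lambda=\ln\frac{14}{15}+\frac1{15}<-0.0023 .
\end{align*}
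Hence $\varphi(\ell)\leq\lambda-4\delta$ for all positive integers $\ell\neq15$. Since $|q|\geq1$, this proves \eqref{score} when $\ell\neq15$.

If $\ell=15$, then $q$ writes $15$ as a sum of $|q|$ powers of two. Merging two equal terms lowers the number of terms by one, and repeated merging ends at the binary expansion $1+2+4+8$. As $q\neq(1,1,1,1)$, we must have $|q|\geq5$, and \eqref{score} follows again.

Suppose now that $q=(1,1,1,1)$. Since $P$ is not principal, its sides $k_1,\dots,k_4$ are not cyclically consecutive. Replace every $f_a$ by $f_1$. We obtain a closed path on a line with steps $\pm1,\pm2,\pm4,\pm8$. The signed distance between two of its vertices is the sum of a set of cyclically consecutive steps. This sum can be $\pm15$ only if the four positive steps are cyclically consecutive. So the path lies in an interval of length $14$. By \eqref{close}, the replacement moves each vertex by less than $15\cdot10^{-4}$. We may therefore take $R=7.01$, and
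\begin{align*}
\frac1n\ln(w_PR^n)=\lambda-4\delta+\ln\frac{7.01}{7.5}\leq\lambda-5\delta .
\end{align*}
This proves the claim.

\medskip

{\bf Step 4: Conclusion.} There are at most $8^{2l}$ polygons with $|q|=l$. Take $n$ so large that $(24n)^2e^{-n\delta}\leq\frac12$. Then Lemma \ref{bound} and \eqref{score} give
\begin{align*}
\sum_{P\ {\rm not\ principal}}w_P\,|I_n(P)|
&\leq|\s^n_+|\,e^{n\lambda}\sum_{l\geq1}(24n)^{2l}e^{-n\delta\max\{5,l\}}\\
&\leq6\,(24n)^{10}\,|\s^n_+|\,e^{n(\lambda-5\delta)} .
\end{align*}
The ratio of this bound to the right-hand side of \eqref{mainterm} is $O(n^{13}e^{-n\delta/2})$, which tends to zero. By Proposition \ref{expansion}, $(-1)^j\A(w_n)>0$ for all sufficiently large even $n$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main1} and Corollary \ref{main2}:}

\begin{proof}
Choose $n_0$ so that, for every even $n\geq n_0$, the conclusion of Theorem \ref{main3} holds and $16e^{-n/30}\leq e^{-n/31}\leq1$. Fix such an $n$. Then $2\|w_n\|_\infty\leq e^{-n/31}$. Proposition \ref{localization}, applied to $w_n$, produces functions $u_\epsilon\in\mathcal C$ with
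\begin{align*}
(-1)^{n/2}\ln\det D^2_{e^{2u_\epsilon}g}\longrightarrow+\infty\qquad\mbox{as }\epsilon\to0 .
\end{align*}
By Lemma \ref{quadratic}, the same proposition applied to a single cosine of small amplitude produces a family in $\mathcal C$ along which this quantity tends to $-\infty$. This proves Theorem \ref{main1}.

For Corollary \ref{main2}, take $(M,g)=(\s^n,g_0)$, let $\mathscr P$ consist of the restrictions to $\s^n$ of the polynomials of degree at most $m$, and use the first of these two families.
\end{proof}

\end{document}
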